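\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{a4wide}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ub}{{\underline{u}}}
\newcommand{\nn}[1]{\langle\!\langle #1 \rangle\!\rangle}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\begin{document}

\title[Backreaction and instability]
{Backreaction and the vacuum instability of five-dimensional
anti-de Sitter space}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that five-dimensional anti-de Sitter space is unstable for the
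vacuum Einstein equations with reflecting boundary conditions. There are
smooth initial data, arbitrarily small in the critical Sobolev norm, whose
developments contain trapped surfaces. Cauchy stability holds in the same
norm. The proof accumulates the backreaction that survives in rescaling
limits of weak gravitational waves.
\end{abstract}

\maketitle

\section{Introduction} \label{sec1}

This paper is about the future of small vacuum perturbations of
anti-de Sitter space (AdS). With reflecting boundary conditions at
conformal infinity, gravitational waves cannot escape. Dafermos and Holzegel
conjectured that there are arbitrarily small perturbations of the AdS
initial data whose vacuum evolution forms a black hole
\cite{Dafermos-Holzegel (2006)}; see also \cite{Anderson (2006)}.

The conjecture depends on how smallness is measured. In a weak norm, such as
the one given by the mass, small data can already be on the verge of
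collapse. Following Moschidis \cite{Moschidis (2023)}, we ask for a norm in
which AdS is Cauchy stable, meaning that sufficiently small data stay small
for any given length of time.

Bizo\'n and Rostworowski found numerical evidence for the conjecture, first
with a scalar field \cite{Bizon-Rostworowski (2011)} and then in vacuum in
five dimensions \cite{Bizon-Rostworowski (2017)}. They observed collapse
after a time of order $\nu^{-2}$, for data of size $\nu$. Moschidis proved
the instability for two spherically symmetric matter models, namely null
dust with an inner mirror \cite{Moschidis (2020)} and massless Vlasov matter
\cite{Moschidis (2023)}. He has also announced a proof for a scalar field.
We are not aware of an earlier proof for the vacuum equations, in any
dimension.

We consider the equation $\Ric(g) = -4g$ in five dimensions, for metrics
with the $SU(2) \times U(1)$ symmetry of
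\cite{Bizon-Chmaj-Schmidt (2005),Bizon-Rostworowski (2017)}. The metrics
have a regular center, and the conformal metric at infinity is held equal to
that of $\R \times S^3$. A solution is described by a pair $X = (B,P)$,
where $B$ measures the squashing of the three-dimensional orbits and $P$ is
proportional to its time derivative. AdS is the solution $X = 0$.
We use a norm $|X|_2$ of $H^2 \times H^1$ type, defined in Section
\ref{sec2}. In four space dimensions, this is the Sobolev exponent that is
invariant under scaling. In the next two statements, $t$ is the time on the
conformal boundary.

\begin{theorem} \label{thm1}
There is a constant $C$ with the following property. For every
$\nu \in (0,1)$ there is a smooth vacuum solution with $|X(0)|_2 \le \nu$,
defined on a time interval $[0,t']$ with $t' \le C \nu^{-2}$, such that the
future Cauchy development of a ball in the time-$t'$ slice contains a closed
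trapped surface.
\end{theorem}

\begin{proposition} \label{propCS}
For every $T < \infty$ there are $\nu_T > 0$ and $C_T < \infty$ such that
any smooth data with $|X(0)|_2 \le \nu_T$ give a smooth solution on $[0,T]$,
with $|X(t)|_2 \le C_T |X(0)|_2$.
\end{proposition}

Together these establish the five-dimensional case of the conjecture, in the
critical norm. We make no claim about stronger norms, or about four
dimensions.

The method has a parallel in Lott's paper \cite{Lott (2018)}. He rescales vacuum
spacetimes and takes a limit in a topology that is too weak for the
quadratic terms in the Einstein equations to converge. The fluctuations
disappear in the limit, but their energy leaves a trace in the geometry.
This is backreaction in the sense of
\cite{Burnett (1989),Huneau-Luk (2024)}. We use such a trace as the step in
an induction. To a given smooth solution we add a weak gravitational wave of
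width $\delta$. As $\delta \rightarrow 0$, the new solution converges to the
old one in the energy norm. However, the blueshift along a certain null ray
does not converge to its old value. At each passage of the ray through the
center it gains a definite factor, which can be computed in a rescaling
limit. The constants in this statement do not depend on the old solution, so
the step can be repeated. Using $n$ returns to the center, we obtain an
arbitrarily large blueshift from data of norm $O(n^{-1/2})$. One more wave is
then amplified enough to collapse.

Several ingredients are due to others. The transfer of energy between nested
shells near the center is the mechanism of
\cite{Moschidis (2020),Moschidis (2023)}; see also the heuristics in
\cite{Dimitrakopoulos-et-al (2015)}. Christodoulou showed that thin shells
form trapped surfaces \cite{Christodoulou (1991)}, and used a large blueshift
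to produce them from small perturbations \cite{Christodoulou (1999)}.
The superposition of waves at widely separated scales is in the spirit of
\cite{Bahouri-Gerard (1999)}. Our local decay estimates are of the types in
\cite{Keel-Smith-Sogge (2002),Morawetz (1968)}.

The paper is organized as follows. Section \ref{sec2} gives the equations
and the norms. Section \ref{sec3} contains the energy estimates and the
proof of Proposition \ref{propCS}. In Section \ref{sec4} we add a
concentrated wave to an arbitrary solution. In Section \ref{sec5} we compute
its backreaction and iterate. Theorem \ref{thm1} is proved in Section
\ref{sec6}, and Section \ref{sec7} comments on the result.

\section{Symmetric vacuum spacetimes} \label{sec2}

\subsection{The equations} \label{subsec2.1}

For $x \in [0, \pi/2)$, put $s = \sin x$, $c = \cos x$ and $r = \tan x$.
Let $\sigma_1, \sigma_2, \sigma_3$ be left-invariant one-forms on $S^3$ for
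which $\frac14 \sum \sigma_i^2$ is the unit round metric. We consider metrics
\begin{equation} \label{metric}
g = c^{-2} \left( - A N^2 dt^2 + A^{-1} dx^2 \right) +
\frac{r^2}{4} \left( e^{2B} (\sigma_1^2 + \sigma_2^2) +
e^{-4B} \sigma_3^2 \right),
\end{equation}
where $A > 0$, $N > 0$ and $B$ are functions of $t$ and $x$. Define $a$, $m$
and $\mu$ by $a = AN$, $A = 1 - m c^4/s^2$ and $\mu = Nm$. Put
\[
U(B) = 1 - \tfrac13 \left( 4 e^{-2B} - e^{-8B} \right), \qquad
Q(B) = \tfrac12 U'(B) - 8B.
\]
Then $U \ge 0$, $U(B) = 8B^2 + O(B^3)$ and $Q(B) = O(B^2)$. For functions of
$(t,x)$, a prime denotes $\partial_x$. Let
$Lf = - r^{-3} (r^3 f')' + 8 s^{-2} f$. In these variables, the vacuum
equations of \cite{Bizon-Rostworowski (2017)} are
\begin{equation} \label{evol}
B_t = aP, \qquad P_t = - aLB + a'B' + F, \qquad
F = - \frac{8 \mu c^4 B}{s^4} - \frac{N Q(B)}{s^2},
\end{equation}
along with
\begin{align} \label{constr}
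N & = N_\infty(t) \exp \Big( - 2 \int_x^{\pi/2} sc \, (P^2 + B'^2) \, dx \Big), &
\mu & = 2 \int_0^x N r^3 \Big( P^2 + B'^2 + \frac{U(B)}{s^2} \Big) dx, \\
a & = N - \frac{\mu c^4}{s^2}, &
a' & = \frac{2 \mu c^3 (1+s^2)}{s^3} - \frac{2 N U(B)}{r}. \notag
\end{align}
The last formula follows from the other three. There is also the equation
$m_t = 4 r^3 A a P B'$. It is a consequence of (\ref{evol}) and
(\ref{constr}), since the difference $W$ of its two sides vanishes at $x=0$
and satisfies $W' = - 2sc(P^2 + B'^2) W$. The positive function $N_\infty$
fixes the time parameter. The boundary time corresponds to $N_\infty = 1$.

\subsection{Norms and local existence} \label{subsec2.2}

We call a function of $x$ {\em even} if it extends to a smooth even
$\pi$-periodic function on $\R$. Let $\cS$ be the space of functions
$s^2 c^4 f$ with $f$ even. A {\em smooth solution} is one for which
$X = (B,P)$ is a smooth curve in $\cS \times \cS$ and $a > 0$. This encodes
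both regularity at the center and the reflecting boundary condition. The
mass $m(t, \pi/2)$ is then constant.

Even functions are the same as smooth $SO(8) \times SO(6)$-invariant
functions on $S^{13} \subset \R^8 \times \R^6$, and
\begin{equation} \label{sphere}
L(s^2 c^4 f) = s^2 c^4 (36 - \triangle_{S^{13}}) f.
\end{equation}
In particular, $L$ has eigenvalues $(6+2l)^2$, $l \ge 0$. After division by
$s^2c^4$, the system (\ref{evol}) is a quasilinear wave equation on $S^{13}$.
Suppose that $X/(s^2c^4) \in H^{l+1} \times H^l$, with $l$ large. Then
(\ref{constr}) and Hardy's inequality give $a \in H^{l+1}$ and
$a'/(sc), F/(s^2c^4) \in H^l$, with locally Lipschitz dependence and tame
bounds. Hence the usual energy method gives a unique local smooth solution
for any data in $\cS \times \cS$ with $a > 0$.

Put $\|f\|^2 = \int f^2 r^3 dx$, $\|f\|_j = \|L^{j/2} f\|$ and
\[
|X|_j^2 = \|B\|_j^2 + \|P\|_{j-1}^2.
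\]
Let $\cH_j$ be the corresponding completion of $\cS \times \cS$. The
inclusion $\cH_{j+1} \subset \cH_j$ is compact. We write $\|f\|_I$ when the
integral is restricted to an interval $I$. Note that
\begin{equation} \label{pot}
r^{3/2} L r^{-3/2} = - \partial_x^2 + V, \qquad
V = \frac{35}{4s^2} + \frac{15}{4c^2}.
\end{equation}
Define
\begin{gather*}
D_1X = |P| + |B'| + \frac{|B|}{sc}, \qquad
D_2X = |P'| + |B''| + \frac{D_1X}{sc}, \qquad \rho[X] = (D_1X)^2, \\
\varpi[X] = \int \rho[X] \, c^{-3} dx, \qquad
\vartheta[X] = \int \rho[X] \, s c^{-3} dx.
\end{gather*}
The solutions of $Lf = 0$ behave like $x^2$ and $x^{-4}$ at the center, and
like $c^4$ and $1$ at infinity. Variation of parameters and Hardy's
inequality show that $|X|_j$ is comparable to $\|D_jX\|$ for $j = 1,2$.
They also give, with $\widetilde{X} = (P, -LB)$,
\begin{equation} \label{hardy}
\| s^{-1} D_2X \| \lesssim |X|_3, \qquad
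\int (D_2X)^2 c^{-3} dx \lesssim \varpi[\widetilde{X}] + |X|_2^2.
\end{equation}
Integrating from $x=0$, one finds that on any interval $I = (0,x_0)$,
\begin{gather} \label{sob}
s|B| \lesssim \|D_1X\|_I, \qquad s D_1X \lesssim \|D_2X\|_I, \qquad
r^3 \rho \lesssim \|D_1X\|_I \|D_2X\|_I, \\
B^2 \lesssim \min(\vartheta, s \varpi), \qquad
s^{3/2} \rho \lesssim \varpi^{1/2} \|D_2X\|_I. \notag
\end{gather}
If $\|D_2X\|_I \le K$ then, with constants depending on $K$, these imply
\begin{equation} \label{prod}
\Big\| \frac{B^2}{s^2} \Big\|_I \lesssim \vartheta, \qquad
\Big\| \frac{B \, D_1X}{s^2} \Big\|_I \lesssim \varpi, \qquad
\| \rho f \|_I \lesssim \varpi^{1/2} \Big( \int f^2 c^{-3} dx \Big)^{1/2}.
\end{equation}

Finally, suppose that $N_\infty = 1$ and $|X|_2 \le K$. Then (\ref{constr})
gives $\mu \lesssim \min(s^2 \vartheta, s^3 \varpi)$,
$|\mu'| \lesssim r^3 \rho$ and $|N'| \lesssim sc\rho$. Hence
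\begin{gather} \label{coef}
|a-1| + s|a'| \lesssim \vartheta, \qquad |a'| \lesssim c \varpi, \qquad
|a''| \lesssim \frac{\varpi}{s} + \rho, \\
\label{Fbound}
|F| \lesssim \frac{\vartheta |B| + B^2}{s^2}, \qquad
|F'| + \frac{|F|}{sc} \lesssim \varpi D_2X + \rho^{3/2} +
\frac{|B| \, D_1X}{s^2}.
\end{gather}

\section{Energy estimates and Cauchy stability} \label{sec3}

\subsection{Two identities} \label{subsec3.1}

Let $a^0$ and $a = a^0 + \alpha$ be positive even functions, depending
smoothly on $t$. Consider a smooth solution $E = (e,f)$ of
\begin{equation} \label{lin}
e_t = af + G_1, \qquad f_t = - aLe + (a^0)' e' + G_2.
\end{equation}
For $j = 1,2,3$, the {\em $j$-th pair} $(\psi, \phi)$ of $E$ is
$r^{3/2}(e,f)$, $r^{3/2}(f,-Le)$ or $r^{3/2}(Le,Lf)$, respectively. We only
use $j=3$ when $\alpha = 0$. Given weights $h_\pm(t,x)$, put
$\bar h = \frac12(h_+ + h_-)$, $\check h = \frac12(h_+ - h_-)$ and
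\[
\cE = \int \Big( \tfrac12 h_+ (\phi + \psi')^2 + \tfrac12 h_- (\phi - \psi')^2
+ \bar h V \psi^2 \Big) dx.
\]
If $h_\pm = 1$ then $\cE = |E|_j^2$.

Let $(g_1,g_2)$ be the $j$-th pair of $G = (G_1,G_2)$, with
$2 \alpha' \psi' + \alpha'' \psi$ added to $g_2$ when $j=2$. We commute
(\ref{lin}) with $L$, using that $(a^0)'/(sc)$ is even. This gives
\begin{gather*}
\psi'_t = (a\phi)' + (j-1) (a^0)' \phi + g_1', \qquad
V^{1/2} \psi_t = V^{1/2} (a \phi + g_1), \\
\phi_t = a (\psi'' - V\psi) + j (a^0)' \psi' + g_2,
\end{gather*}
up to terms whose $L^2(dx)$-norms are $O(|E|_{j-1})$. Those terms are absent
if $a^0 = 1$. Put $T_\pm = \partial_t \mp a \partial_x \pm (2j-1)(a^0)'$.
Integration by parts yields
\begin{align} \label{ident}
\frac12 \frac{d\cE}{dt} = & \: \frac14 \sum_\pm \int (T_\pm h_\pm)
(\phi \pm \psi')^2 dx +
\frac12 \int \big( \bar h_t V + (\check h a V)' \big) \psi^2 dx \\
& + \frac12 \int \check h \alpha' (\phi^2 - \psi'^2) \, dx +
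\cE\big( (\psi,\phi), (g_1,g_2) \big) + O(|E|_{j-1} |E|_j). \notag
\end{align}
Here $\cE(\cdot,\cdot)$ is the polarization of $\cE$. The last constant
depends only on $a^0$ and $\sup |h_\pm|$.

The second identity involves a cutoff $\chi(x)$ that is one near the center:
\begin{align} \label{lagr}
\frac{d}{dt} \int \chi^2 ef \, dx = & \int \chi^2 a \Big( f^2 - e'^2 -
\Big( \frac{13}{2s^2} + \frac{3}{2c^2} \Big) e^2 \Big) dx -
\int (\chi^2 a)' \Big( ee' + \frac{3e^2}{2sc} \Big) dx \\
& + \int \chi^2 \big( G_1 f + G_2 e + (a^0)' ee' \big) dx. \notag
\end{align}

\begin{lemma} \label{lembasic}
Suppose that $a^0 = 1$ and $K^{-1} \le a \le K$ on a time interval
$J = [t_a,t_b]$. Then, with a constant depending only on $K$,
\[
\sup_J |E|_2^2 + \int_J \varpi[E] \, dt \lesssim |E(t_a)|_2^2 +
\int_J |E|_2 \Big( |G|_2 + \|a''f\| + (1 + \|a'\|_\infty) |E|_2 \Big) dt.
\]
\end{lemma}
\begin{proof}
Use (\ref{ident}) with $j=2$. The choice $h_\pm = 1$ bounds $\sup |E|_2^2$.
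With $h_\pm = \pm \chi$, the second integral contains the negative term
$\frac12 \int \chi a V' \psi^2 dx$. The other terms are controlled by the
right-hand side in the lemma. Since $V' \sim - \frac{35}{2} x^{-3}$, this
bounds $\iint \chi f^2 dx \, dt$. Then (\ref{lagr}) bounds
$\iint \chi^2 (e'^2 + e^2/s^2) \, dx \, dt$. Away from the center,
$\varpi[E]$ is controlled by $|E|_1^2$.
\end{proof}

\subsection{Continuation} \label{subsec3.2}

\begin{proposition} \label{propcont}
Let $X$ be a smooth solution on $[0,T)$, with $T < \infty$ and
$N_\infty = 1$. If $\sup |X|_2 < \infty$, $\int_0^T \varpi[X] \, dt < \infty$
and $\inf a > 0$, then $X$ extends smoothly past time $T$.
\end{proposition}
\begin{proof}
We first bound $|X|_3 = |\widetilde{X}|_2$. The pair $\widetilde{X}$ solves
(\ref{lin}) with $a^0 = 1$ and $G = (a'B' + F, -[L,a]P)$. Differentiating
(\ref{constr}) once more gives
$|a'''| \lesssim \varpi/s^2 + D_1X \, D_2X$. With (\ref{coef}), it follows
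that
\[
D_2G + |a'' LB| \lesssim \varpi \Big( D_2\widetilde{X} + \frac{D_2X}{s} \Big)
+ \rho \, D_2X + \frac{|B| \, D_2X + \rho}{s^2}.
\]
We use (\ref{hardy})--(\ref{prod}) and the inequality
$\rho/s \lesssim \int (D_2X)^2 dx$. The norm of the right-hand side is then at
most a constant times
$(1 + \varpi) |X|_3 + \varpi^{1/2} \varpi[\widetilde{X}]^{1/2}$.
Choose $t_a < T$ so that $\int_{t_a}^T (1+\varpi) \, dt$ is small. These
terms can then be absorbed in Lemma \ref{lembasic}, so $|X|_3$ is bounded.
By (\ref{hardy}), $D_1X$ is bounded too.

We next bound the time derivatives. Write (\ref{evol}) as $X_t = \cT(X)X$,
where
\[
\cT(X)(b,p) = \big( ap, \: - aLb + a'b' + Mb/s^2 \big), \qquad
M = - 8 \mu c^4/s^2 - N Q(B)/B.
\]
By (\ref{constr}) and (\ref{sob}), the functions $a$, $sa'$, $s^2a''$, $M$
and $sM'$ in $L^\infty$ depend smoothly on $X \in \cH_2$, with derivatives
that are bounded on bounded sets. By (\ref{hardy}), the same is true of the
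operator $\cT(X) : \cH_3 \rightarrow \cH_2$. Along our solution, $a'$,
$sa''$, $M/s$ and $M'$ are bounded. So for $Y = (b,p)$,
\[
\|a''p\| + \|a'b' + Mb/s^2\|_1 \lesssim |Y|_2, \qquad
|Y|_3 \lesssim |\cT(X)Y|_2 + |Y|_2.
\]
Let $l \ge 2$. Suppose that $\partial_t^i X$ is bounded in $\cH_2$ for
$i < l$ and in $\cH_3$ for $i < l-1$; this is known when $l=2$.
Differentiating the equation $l-1$ times and then $l$ times gives
\[
|\partial_t^{l-1} X|_3 + |(\partial_t - \cT(X)) \partial_t^l X|_2
\lesssim 1 + |\partial_t^l X|_2.
\]
Lemma \ref{lembasic} and Gronwall's inequality bound $|\partial_t^l X|_2$.
By induction, all time derivatives of $X$ are bounded in $\cH_3$.

Finally, write $B = s^2c^4 f$. By (\ref{sphere}),
$(36 - \triangle_{S^{13}}) f = (a'B' + F - P_t)/(a s^2 c^4)$.
The bounds that follow apply equally to all time derivatives. The right-hand
side is $O(s^{-2} + c^{-1})$. Integrating this ordinary differential equation
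from the endpoints gives $f' = O(1/s)$ and $f = O(1 + |\log s|)$. The
right-hand side is therefore $O(1 + \log^2 s)$, so $f$ is bounded in $C^1$.
If $f$ is bounded in $C^l$ then the right-hand side is bounded in $C^{l-1}$,
and so $f$ is bounded in $C^{l+1}$. Thus $X$ extends smoothly to time $T$,
where local existence applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propCS}]
Put $y(t)^2 = \sup_{[0,t]} |X|_2^2 + \int_0^t \varpi[X] \, dt$. While $y$ is
small, we have $\frac12 \le a \le 1$. Also, by (\ref{prod})--(\ref{Fbound}),
\[
\|a'B' + F\|_1 + \|a''P\| + \|a'\|_\infty \lesssim \varpi.
\]
Lemma \ref{lembasic} gives
$y(t)^2 \lesssim y(0)^2 + y(t)^3 + \int_0^t y^2 dt$. The claim follows from
Gronwall's inequality, a continuity argument and Proposition \ref{propcont}.
\end{proof}

For these small solutions the mass is comparable to $|X|_1^2$. Hence
\begin{equation} \label{mass}
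m(t,x) + |X(t)|_1^2 \lesssim |X(0)|_1^2.
\end{equation}

\section{Concentrated waves on a background} \label{sec4}

\subsection{Backgrounds and weights} \label{subsec4.1}

Fix an integer $n \ge 1$ and put $\xi = \pi/4$. Let $X^0$ be a smooth
solution on $[0,T]$, not necessarily small. We parametrize time so that
$N^0(t,0) = a^0(t,0) = 1$. Extend $a^0$ to $x \in \R$ as an even function.
Define $v$ by $v_t = a^0 v'$ and $v(0,x) = x$. Then
$v(t,x+\pi) = v(t,x) + \pi$.

The curve $x = x(t)$ on which $v = \xi$ represents a radial null ray,
reflected at the center and at infinity. It reaches the center at the times
$t_k$ defined by $v(t_k,0) = \xi + k\pi$. We call $X^0$ a {\em background} if
$t_n < T$ and $v(T,0) < (n+1)\pi$. Put $\kappa(t) = v'(t,0)$,
$\kappa_k = \kappa(t_k)$, $t_{-1} = 0$ and $\kappa_{-1} = 1$. The logarithmic
blueshift between successive passages is
\begin{equation} \label{blue}
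\ell_k = \log \frac{\kappa_k}{\kappa_{k-1}} =
\int_{t_{k-1}}^{t_k} (a^0)'(t,x(t)) \, dt, \qquad 0 \le k \le n.
\end{equation}
It does not depend on the time parametrization.

We will consider families depending on $\delta \rightarrow 0$. There are two
kinds of constants, and the distinction is essential. In Sections
\ref{sec4} and \ref{sec5}, and in Subsection \ref{subsec6.1}, the constant in
$\lesssim$ depends only on $n$ and on the number $K$ in Proposition
\ref{propadd}. The symbols $O(\cdot)$ and $o(\cdot)$ refer to
$\delta \rightarrow 0$ with everything else fixed, including the background.
They are uniform in $t$.

Let $H \ge 1$ be a smooth $\pi$-periodic function with $H(\xi) = 1$. Put
\[
h_j = H(v) (v')^{1-2j}, \qquad \omega_j(t) = h_j(t,0), \qquad
R(t) = \delta/\kappa(t).
\]
Let $\cE_j$ be the energy of the $j$-th pair, with weights
$h_\pm(t,x) = h_j(t, \pm x)$. Define
\[
\nn{E}^2 = \delta^{-2} \cE_1(E) + \cE_2(E), \qquad
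\cD[E] = \omega_2 \Big( \varpi[E] +
\frac{1}{R} \int \frac{\rho[E] \, r^3}{(x+R)^2} \, dx \Big).
\]
Note that $\omega_2 = \omega_1 R^2/\delta^2$. Splitting the integral for
$\vartheta$ at $x = R$ shows that
\begin{equation} \label{theta}
\varpi[E] + \vartheta[E]/R \lesssim \omega_2^{-1} \cD[E].
\end{equation}

Choose a small $x_0 > 0$ so that on $|x| \le 2x_0$ the functions $a^0$,
$N^0$, $v'/\kappa$ and $h_j/\omega_j$ lie in $[\frac12,2]$, and
$D_1X^0 \le 1$. We also require that
$\omega_j(t)/\omega_j(t_k) \in [\frac12,2]$ for $|t - t_k| \le 8x_0$.
Put $I = (0,x_0)$. Applying the norm equivalence of Subsection
\ref{subsec2.2} to a cutoff of $E$ gives
\begin{equation} \label{local}
\|D_1E\|_I \lesssim \omega_2^{-1/2} R \, \nn{E}, \qquad
\|D_2E\|_I \lesssim \omega_2^{-1/2} \nn{E} + O(|E|_1).
\end{equation}

The function $h = h_j$ solves the transport equation
\begin{equation} \label{transp}
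h_t - a^0 h' + (2j-1)(a^0)' h = 0.
\end{equation}
Suppose that near an endpoint of $[0,\pi/2]$, the weight $h_+$ is a smooth
solution of (\ref{transp}) and $h_-$ is its reflection in that endpoint. Then
\begin{equation} \label{cancel}
\bar h_t V + (\check h a^0 V)' =
a^0 (2 \check h' V + \check h V') + (2-2j) (a^0)' \check h V
\end{equation}
is bounded there, because $\check h$ is odd. So when $\alpha = 0$ and $G=0$,
the derivative of $\cE_j$ is of lower order.

\subsection{A linear estimate} \label{subsec4.2}

\begin{lemma} \label{lemlin}
Let $E$ be a family of solutions to (\ref{lin}) on intervals
$J = [t_a,t_b] \subset [0,T]$, with $|E|_0 = o(\delta)$, $|E|_1 = O(\delta)$
and $|E|_2 = O(1)$. Suppose that $\frac14 \le a \le 4$ on $I$, that
$\alpha' = o(1)$ off $I$, and that
\[
\int_J \|\alpha\|_\infty dt = o(1), \qquad
\int_J \|\alpha'\|_\infty dt \le 1.
\]
Then
\[
\sup_J \nn{E} + \Big( \int_J \cD[E] \, dt \Big)^{1/2} \lesssim \nn{E(t_a)} +
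\int_J \Big( \nn{G} + \| \bar h_2^{1/2} \alpha'' f \| \Big) dt + o(1).
\]
\end{lemma}
\begin{proof}
Let $\chi$ be a cutoff that is one on $[0,x_0/2]$ and is supported in
$[0,x_0)$. Put $\gamma = \chi R/(x+R)$ and $\Gamma = \frac{\pi}{2} - \gamma$.
For $j = 1,2$, we apply (\ref{ident}) with the weights
\[
\Big( (n+4)\pi - v(t, \pm x) \pm \Gamma \Big) h_j(t, \pm x).
\]
The resulting energy $\widetilde{\cE}_j$ is comparable to $\cE_j$. Where
$\gamma = 0$, the first weight solves (\ref{transp}). The second is its
reflection in $\pi/2$, since $v(t,\pi - x) = v(t,-x) + \pi$. Near the center,
the part of the weights that does not involve $\Gamma$ is also of the type in
(\ref{cancel}).

The part $\pm \Gamma h_j(t, \pm x)$ contributes the following density on
$(0,x_0/2)$:
\begin{equation} \label{good}
- \frac{a}{4} \Gamma' \sum_\pm h_j(t, \pm x) (\phi \pm \psi')^2 +
\frac{a}{2} \bar h_j (\Gamma V)' \psi^2.
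\end{equation}
Here $\Gamma' = R/(x+R)^2$. Since $x \Gamma' \le \frac14$ and
$\Gamma > \frac12$, we have $-(\Gamma V)' \gtrsim x^{-3}$.

The remaining terms in the first three integrals of (\ref{ident}) are of
three kinds. The first is $O(\psi^2/x)$, whose integral is
$O(|E|_{j-1}|E|_j) = o(\delta^{4-2j})$. The second is the energy density
times a factor that is
$\lesssim \|\alpha'\|_\infty + O(\|\alpha\|_\infty) + o(1)$. The third is the
energy density on $(0,x_0/2)$ times $\Gamma_t = O(\gamma)$. There
$\gamma \le \theta \Gamma' + R/\theta$ for every $\theta > 0$, so this term is
absorbed by (\ref{good}), up to $O(\delta) \widetilde{\cE}_j$.

The part $2\alpha'\psi'$ of $g_2$ gives a term of the second kind. Gronwall's
inequality now bounds $\sup \nn{E}$, along with the spacetime integrals of
(\ref{good}). For $j=1$ this controls the second term of $\cD[E]$. For $j=2$
it controls $\iint \omega_2 f^2 dx \, dt$. In both cases, the region
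$x \ge x_0/2$ contributes $o(1)$.

For the rest of $\varpi[E]$, multiply (\ref{lagr}) by $\omega_2$ and
integrate in time. The boundary terms, and the terms with $\alpha'$ or $G$,
are bounded using (\ref{local}). The terms with $\chi'$ or $(a^0)'$ are
$O(\delta)$. The term with $\partial_t \omega_2$ is
$O(\delta^{1/2} \varpi[E]^{1/2})$, and can be absorbed.
\end{proof}

Let $C_0$ be a large absolute constant; it only has to accommodate the two
profiles fixed in Sections \ref{sec5} and \ref{sec6}. A
{\em wave of size $\eps$} is a family $Z = (z,\zeta)$ of smooth solutions on
$[0,T]$ to
\begin{equation} \label{wave}
z_t = a^0 \zeta, \qquad \zeta_t = - a^0 Lz + (a^0)' z' + \beta z,
\end{equation}
such that at some fixed time,
\begin{equation} \label{wavesize}
|Z|_0 = o(\delta), \qquad
\cE_j(Z)^{1/2} \le C_0 \eps \delta^{2-j} \quad (j = 1,2,3).
\end{equation}
Here $\beta(t,x)$ is smooth, even and independent of $\delta$.

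By (\ref{sphere}), the evolution (\ref{wave}) is bounded on each $\cH_j$.
By (\ref{ident}) and (\ref{cancel}), $\cE_j(Z)$ is then constant up to
$o(\delta^{4-2j})$. So (\ref{wavesize}) holds at all times, with $2C_0$ in
place of $C_0$. Lemma \ref{lemlin} gives
\begin{equation} \label{wavediss}
\int_0^T \cD[Z] \, dt \lesssim \eps^2.
\end{equation}
At time zero we have $h_2 = H \ge 1$, and $Z(0)$ tends weakly to zero in
$\cH_2$. Hence for small $\delta$,
\begin{equation} \label{cost}
|X^0(0) + Z(0)|_2^2 \le |X^0(0)|_2^2 + 5 C_0^2 \eps^2.
\end{equation}

\subsection{The nonlinear solution} \label{subsec4.3}

\begin{proposition} \label{propadd}
Given $n$ and $K$, there is some $\sigma_0 > 0$ with the following property.
Let $Z$ be a wave of size $\eps$ on a background $X^0$. Let
$0 < \sigma \le \sigma_0$ and $T_\delta \le T$. Suppose that for small
$\delta$, on $[0,T_\delta]$,
\begin{equation} \label{hyp}
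\eps \omega_2^{-1/2} \le K, \qquad \vartheta[Z] \le \sigma^2, \qquad
\int_0^{T_\delta} \omega_2^{-1/2} \cD[Z] \, dt \le \eps \sigma.
\end{equation}
Then for small $\delta$, the solution $X$ with data $X^0(0) + Z(0)$ and
$N_\infty = N^0_\infty$ is smooth on $[0,T_\delta]$. The difference
$E = X - X^0 - Z$ satisfies
\begin{equation} \label{concl}
\sup \nn{E} + \Big( \int \cD[E] \, dt \Big)^{1/2} \lesssim \eps \sigma.
\end{equation}
\end{proposition}
\begin{proof}
We argue by continuity. Consider an initial time interval, depending on
$\delta$, on which $X$ is smooth and the left-hand side of (\ref{concl}) is
at most $M \eps \sigma$. The constant $M$ will depend only on $n$ and $K$,
and we assume that $M \sigma_0 \le 1$. Put $Y = (b,p) = Z + E$. In this
proof, $\rho$, $\varpi$ and $\vartheta$ refer to $Y$. From (\ref{theta}),
(\ref{local}) and (\ref{hyp}),
\begin{gather} \label{boot}
|Y|_1 = O(\delta), \qquad |Y|_2 = O(1), \qquad
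\|D_2Z\|_I + \|D_2E\|_I \lesssim 1, \\
\vartheta \lesssim (M\sigma)^2, \qquad
\int (\varpi + \vartheta/R) \, dt \lesssim \sigma + (M\sigma)^2. \notag
\end{gather}
Put $\lambda = \delta/(s+\delta)$. By (\ref{sob}), we have $b = O(\lambda)$
and $sD_1Y = O(1)$, while $\rho = O(\delta)$ off $I$.

\smallskip
{\em Step 1. The coefficients.}
Write $N - N^0 = N_1 + N_2$, where $N_1$ is the part that is linear in $Y$.
Split $\mu - \mu^0$, $\alpha = a - a^0$ and $Q(B) - Q(B^0)$ in the same way.
We have
\[
N = N^0 \exp \Big( - 4 \int_x^{\pi/2} sc \, (P^0 p + (B^0)' b') \, dx
- 2 \int_x^{\pi/2} sc \, (p^2 + b'^2) \, dx \Big).
\]
Since $D_1X^0 = O(sc^3)$, the first integral is $O(|Y|_1)$. The second is
both $\lesssim \vartheta$ and $O(\lambda^2)$. The linear part of
$P^2 + B'^2 + U(B)/s^2$ is bounded by a multiple of $D_1X^0 \, D_1Y$, and the
remainder by a multiple of $\rho$. On $I$ these multiples are $\lesssim 1$.
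Substitution in (\ref{constr}) gives
\begin{gather} \label{al1}
|N_1| + s^{-3} |\mu_1| + |\alpha_1| + |\alpha_1'| = O(|Y|_1), \qquad
\alpha_1'' = O(|Y|_1/s + s D_1Y), \\
\label{al2}
|N_2| + s^{-2} |\mu_2| + |\alpha_2| + s |\alpha_2'| = O(\lambda^2), \qquad
\alpha_2'' = O(\lambda^2/s^2 + \rho).
\end{gather}
On $I$ it also gives the analog of (\ref{coef}),
\begin{equation} \label{al3}
|\alpha_2| + s|\alpha_2'| \lesssim \vartheta + O(\delta^2), \quad
|\alpha_2'| \lesssim \varpi + O(\delta^2), \quad
|\alpha_2''| \lesssim \frac{\varpi + O(\delta)}{s} + \rho.
\end{equation}
For small $\sigma_0$, these bounds and (\ref{boot}) show that $\alpha$
satisfies the hypotheses of Lemma \ref{lemlin}. They also show that $a$ has a
positive lower bound, including at time zero.

The pair $E = (e,f)$ solves (\ref{lin}), with zero initial data and
\[
G = \big( \alpha \zeta + \alpha P^0, \:
- \alpha Lz + \alpha' b' - \alpha LB^0 + \alpha' (B^0)' + F - F^0 - \beta z \big).
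\]
We write $G = \cK Y - (0,\beta z) + G^{\rm mix} + G^{\rm main}$. Here
\begin{align*}
\cK Y & = \big( \alpha_1 P^0, \: - \alpha_1 LB^0 + \alpha_1' (B^0)' + F_1 \big), \\
G^{\rm main} & = \big( \alpha \zeta, \: - \alpha Lz + \alpha' b' + F_* \big),
\qquad F_* = - \frac{8 c^4 \mu_2 b}{s^4} - \frac{N Q_2}{s^2},
\end{align*}
and $F_1$ is the linear part of $F - F^0$. By (\ref{al1}), the operator
$\cK(t)$ is bounded from $\cH_1$ to $\cH_2$. It depends continuously on $t$.
On $I$, the function $F_*$ satisfies (\ref{Fbound}) with $Y$ in place of $X$,
and with $O(\delta^2)$ added to $\vartheta$ and $\varpi$.

The term $G^{\rm mix}$ consists of $\alpha_2 P^0$, $\alpha_2 LB^0$,
$\alpha_2' (B^0)'$ and
\[
\frac{8c^4(\mu_2 B^0 + \mu_1 b)}{s^4}, \qquad
\frac{N_2 Q(B^0) + (N - N^0) Q'(B^0) b}{s^2}.
\]
We use (\ref{al1}), (\ref{al2}) and $B^0, P^0 \in \cS$. Since
$\|c^2 \lambda^2\| = O(\delta^{3/2})$ and
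$\|c^2 \lambda^2/s\| + \|s\rho\| = O(\delta)$, we obtain
\begin{equation} \label{mix}
|G^{\rm mix}|_1 = O(\delta^{3/2}), \qquad |G^{\rm mix}|_2 = O(\delta^{1/2}).
\end{equation}

\smallskip
{\em Step 2. The linear terms disappear.}
We claim that $|Y|_0 = o(\delta)$. We have
\[
Y_t = \big( a^0 p, \: - a^0 Lb + (a^0)' b' \big) + \cK Y + G^{\rm mix} +
\big( \alpha p, \: - \alpha Lb + \alpha' b' + F_* \big).
\]
The expression $-\alpha Lb + \alpha' b'$ is in divergence form, and
$\|F_*\|_{-1} \lesssim \|sc F_*\|$. So the $\cH_0$-norm of the last term is
$O(\delta (\vartheta^{1/2} + \delta))$. By (\ref{boot}), its time integral is
$O(\delta^{3/2})$.

The family $Y/\delta$ is bounded in $\cH_1$ and equicontinuous in $\cH_0$.
Hence any sequence has a subsequence that converges uniformly in $\cH_0$.
If $S$ is the propagator of (\ref{wave}) with $\beta = 0$, then the limit
satisfies
\[
Y_\infty(t) = \int_0^t S(t,\tau) \, \cK(\tau) Y_\infty(\tau) \, d\tau.
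\]
Gronwall's inequality in $\cH_1$ gives $Y_\infty = 0$, which proves the claim.

Thus $|E|_0 = o(\delta)$, and $Y/\delta$ tends weakly to zero in $\cH_1$.
The operator $\cK$ is compact on $\cH_1$. By (\ref{al1}), the map
$Y \mapsto \alpha_1$ is compact from $\cH_1$ to $C^0$. Therefore
\begin{equation} \label{weak}
\nn{\cK Y} = o(1), \qquad \|\alpha_1\|_\infty = o(\delta).
\end{equation}

\smallskip
{\em Step 3. The quadratic terms.}
By (\ref{wavesize}), (\ref{mix}) and (\ref{weak}), we have
$\nn{G - G^{\rm main}} = o(1)$. Off $I$, we have $\alpha = o(\delta)$,
$\alpha' = O(\delta)$, $\alpha'' = O(1)$ and $b = O(\delta)$. So that region
contributes $o(1)$ to $\nn{G^{\rm main}}$ and to
$\|\bar h_2^{1/2} \alpha'' f\|$.

On $I$ we use (\ref{prod}), (\ref{boot}), (\ref{al1}), (\ref{al3}) and
(\ref{weak}). For the first pair of $G^{\rm main}$, they give
\[
\|D_1 G^{\rm main}\|_I \lesssim \vartheta + o(\delta).
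\]
In the second pair, the terms with the most derivatives are $\alpha L\zeta$,
$\alpha (Lz)'$ and $\alpha Lz/s$. Their norms on $I$ are
\[
\lesssim (\vartheta + o(\delta)) \, \omega_3^{-1/2} \cE_3(Z)^{1/2}
\lesssim \vartheta/R + o(1).
\]
Up to terms of norm $o(1)$, the other terms in the second pair, and
$\alpha'' f$, are bounded pointwise by a constant times
\[
\varpi (D_2Z + D_2E) + \rho \, (D_1Z + D_1E) + |b| \, D_1Y/s^2.
\]
By (\ref{prod}), this has norm $\lesssim \varpi[Z] + \varpi[E]$ on $I$.
Inserting the weights and using (\ref{theta}), we get
\[
\nn{G} + \|\bar h_2^{1/2} \alpha'' f\| \lesssim
\omega_2^{-1/2} \big( \cD[Z] + \cD[E] \big) + o(1).
\]

By Lemma \ref{lemlin} and (\ref{hyp}), the left-hand side of (\ref{concl}) is
at most $C \eps \sigma (1 + M^2 \sigma) + o(1)$, where $C$ depends only on
$n$ and $K$. Take $M = 4C$ and $M^2 \sigma_0 \le 1$. For small $\delta$ this
improves the assumed bound. Proposition \ref{propcont}, applied in the
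boundary time, completes the continuity argument.
\end{proof}

\section{Backreaction on the blueshift} \label{sec5}

\subsection{The rescaling limit} \label{subsec5.1}

After rescaling at the center, the linearization of (\ref{evol}) becomes
\[
b_{tt} = b'' + \frac3x b' - \frac{8}{x^2} b, \qquad x \in (0,\infty).
\]
The rescaled quadratic parts of $m$ and $a'$, for $Y = (b,p)$, are
\[
{\mathfrak m} = 2 \int_0^x \big( x^3 (p^2 + b'^2) + 8xb^2 \big) dx, \qquad
q[Y] = \frac{2 {\mathfrak m}}{x^3} - \frac{16 b^2}{x}.
\]
Given $\Phi \in C_c^\infty(2,3)$, let $b_\flat$ be the solution for which
$x^{3/2}(b, b_t) = (\Phi, -\Phi')$ at time zero. Put
$q_\flat = q[(b_\flat, \partial_t b_\flat)]$. This function is smooth and odd
in $x$. By conservation of energy, $x^3 q_\flat$ is bounded. Define
\[
c_{\rm in} = \int_0^\infty q_\flat(-x,x) \, dx, \qquad
c_{\rm out} = \int_0^\infty q_\flat(x,x) \, dx.
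\]

\begin{lemma} \label{lemmodel}
One can choose $\Phi$ so that $c_{\rm in} > c_{\rm out} \ge 0$.
\end{lemma}
\begin{proof}
Write $b = b_\flat$. We have ${\mathfrak m}_t = 4x^3 b_t b'$. So along the
cones $t = \mp x$,
\[
\frac{d {\mathfrak m}}{dx} = 2x^3 (b_t \mp b')^2 + 16 x b^2, \qquad
\int_0^\infty q_\flat \, dx = 2 \int_0^\infty x (b_t \mp b')^2 dx.
\]
In particular, $c_{\rm out} \ge 0$. On both cones, $b$ and ${\mathfrak m}$
vanish for $x \le 1$.

The function $\psi = x^{3/2} b$ satisfies
$\psi_{tt} - \psi'' + \frac{35}{4} x^{-2} \psi = 0$. For $t \ge -\frac32$,
the energy inequality shows that $\psi - \Phi(x-t)$ has energy at most
$C \int \Phi^2$, with $C$ absolute. Since $\Phi(x-t)$ vanishes for $x \le t$,
it follows that
\[
c_{\rm out} \le \sup_x {\mathfrak m}(x,x) \le C' \int \Phi^2.
\]
At time $-\frac32$, the function $\Phi(x-t)$ is supported in
$(\frac12,\frac32)$. Hence
\[
c_{\rm in} \ge \frac49 \Big( {\mathfrak m}(-\tfrac32, \tfrac32) -
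16 \int_1^{3/2} x \, b(-x,x)^2 dx \Big) \ge
\frac49 \int \Phi'^2 - C' \int \Phi^2.
\]
Any $\Phi$ with $\int \Phi'^2 / \int \Phi^2$ sufficiently large will do.
\end{proof}

We fix such a $\Phi$ and put $c_1 = \frac12 (c_{\rm in} - c_{\rm out})$. The
next proposition is the backreaction statement. Neither $c_1$ nor $\eta_*$
depends on the background.

\begin{proposition} \label{propback}
For each $n$ there is some $\eta_* > 0$ with the following property. Let
$X^0$ be a background with $\ell_k \ge 0$ for $0 \le k \le n$. Given
$\eps > 0$, put $\eta_k = \eps^2 \kappa_k^3$, and suppose that
$\eta_n \le \eta_*$. Then there is a background $X$, with blueshifts
$\widetilde{\ell}_k$, such that
\[
\widetilde{\ell}_k \ge \ell_k + c_1 \eta_k \quad (0 \le k \le n), \qquad
|X(0)|_2^2 \le |X^0(0)|_2^2 + 5 C_0^2 \eps^2.
\]
The boundary time of its $n$-th passage can be taken arbitrarily close to
that of $X^0$.
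\end{proposition}
\begin{proof}
Write $\eta = \eta_n$. Taking $H$ large outside a small neighborhood of
$\xi + \pi \Z$, we arrange that $\omega_2 \ge \frac12 \kappa_n^{-3}$ on
$[0,T]$.

We first construct the wave. Put
\[
\tau = \tfrac12 \big( v(t,x) + v(t,-x) \big), \qquad
y = \tfrac12 \big( v(t,x) - v(t,-x) \big).
\]
These are conformal coordinates for the background, in which the center is
$y=0$ and infinity is $y = \pi/2$. Let $\Psi$ solve
\[
\Psi_{\tau\tau} - \Psi_{yy} + V(y) \Psi = 0, \qquad
(\Psi, \Psi_\tau) \big|_{\tau = \xi} =
\big( \delta^{3/2} \Phi(y/\delta), \: - \delta^{1/2} \Phi'(y/\delta) \big).
\]
This is the linearized equation on AdS, with the boundary behavior given by
$\cS$. Its frequencies are $6+2l$, so $\Psi$ is $\pi$-periodic in $\tau$.
Put $z = \eps r^{-3/2} \Psi(\tau,y)$ and $\zeta = z_t/a^0$. The function
$\psi = r^{3/2} z$ satisfies
\[
(\psi_t/a^0)_t - (a^0 \psi')' + a^0 v'(t,x) v'(t,-x) V(y) \psi = 0.
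\]
The poles of $v'(t,x) v'(t,-x) V(y) - V(x)$ cancel at both endpoints, leaving
an even function. Hence $Z = (z,\zeta)$ solves an equation of the form
(\ref{wave}).

Near the $k$-th passage, rescale by putting $R_k = \delta/\kappa_k$,
$t = t_k + R_k \widehat{t}$ and $x = R_k \widehat{x}$. By periodicity,
\begin{equation} \label{limit}
z \longrightarrow \eta_k^{1/2} \, b_\flat(\widehat{t}, \widehat{x})
\end{equation}
smoothly on compact sets. At time $t_0$, the support of $Z$ is in a fixed
compact set of values of $\widehat{x}$. As
$\omega_j(t_0) = \kappa_0^{1-2j}$, it follows that $Z$ is a wave of size
$\eps$.

By (\ref{local}) and (\ref{wavediss}), the hypotheses (\ref{hyp}) hold with
$T_\delta = T$, $K=1$ and $\sigma \lesssim \eta^{1/2}$. If $\eta_*$ is small
then Proposition \ref{propadd} gives a solution $X = X^0 + Y$, with
$Y = Z + E$. We keep the notation of its proof.

Let $\widetilde{x}(t)$ be the ray of $X$ that starts at $\xi$. Along it,
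$dv/dt = - \alpha v'$. By (\ref{al2}), (\ref{al3}), (\ref{weak}) and
(\ref{theta}),
\begin{equation} \label{shift}
|v(t, \widetilde{x}(t)) - \xi| \lesssim
\delta \int_0^T \omega_2^{-1} \cD[Y] \, dt + o(\delta) \lesssim \eta \delta.
\end{equation}
So the new ray and its passage times converge to the old ones. The other rays
converge too. Hence $X$ is a background, after reparametrizing time. In
formula (\ref{blue}) for $\widetilde{\ell}_k$, the part $(a^0)'$ of $a'$
contributes $\ell_k + o(1)$. It remains to integrate $\alpha'$ along the new
ray.

Where the ray is outside $I$, we have $\alpha' = O(\delta)$. Near the $k$-th
passage, (\ref{constr}), (\ref{sob}) and (\ref{local}) give
\[
|\alpha'| \lesssim s^{-3} \|D_1Y\|_I^2 + O(\delta)
\lesssim \eta_k R_k^2 s^{-3} + O(\delta)
\]
on $I$. Thus, for $M \ge 1$, the part of the ray with
$MR_k \le |x| \le x_0$ contributes $\lesssim \eta_k M^{-2} + o(1)$.

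On the part with $|x| \le MR_k$, we have
$|N - 1| + |B| \lesssim \eta^{1/2}$. So (\ref{constr}) gives
\[
|\alpha' - q[Z]| \lesssim \eta^{1/2} \varpi[Y] +
\varpi[E]^{1/2} \big( \varpi[Z] + \varpi[E] \big)^{1/2} + O(\delta).
\]
Here $\omega_2$ is comparable to $\kappa_k^{-3}$. By (\ref{wavediss}) and
(\ref{concl}), the time integral of the right-hand side is
$\lesssim \eta^{1/2} \eta_k$. By (\ref{limit}), $q[Z] \, dt$ converges to
$\eta_k q_\flat \, d\widehat{t}$. By (\ref{shift}), the rescaled ray is at
distance $\lesssim \eta$ from the line $\widehat{x} = - \widehat{t}$.

Since $q_\flat$ is odd, the ingoing half of the $k$-th passage contributes
$c_{\rm in} \eta_k$ and the outgoing half contributes $- c_{\rm out} \eta_k$.
The errors are $\lesssim (M^{-2} + C_M \eta^{1/2}) \eta_k + o(1)$, where
$C_M$ depends only on $M$. Now $\widetilde{\ell}_k$ involves the ingoing half
of passage $k$ and, if $k \ge 1$, the outgoing half of passage $k-1$.
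Since $\eta_{k-1} \le \eta_k$, the main term in
$\widetilde{\ell}_k - \ell_k$ is at least $2c_1 \eta_k$. We choose $M$ and
then $\eta_*$ in terms of $n$, and finally take $\delta$ small. The bound on
$|X(0)|_2$ is (\ref{cost}).
\end{proof}

\subsection{Iteration} \label{subsec5.2}

\begin{proposition} \label{propiter}
There is an absolute constant $C_1$ such that for every $n$ and every
$\ell < \infty$, there is a background with
\[
|X^0(0)|_2^2 \le \frac{C_1}{n+1}, \qquad \ell_k \ge 0 \quad (0 \le k \le n),
\qquad \ell_n \ge \ell.
\]
Its $n$-th passage occurs before the boundary time $(n+1)\pi$.
\end{proposition}
\begin{proof}
Fix $\eta \in (0,\eta_*]$ such that $\theta = 3c_1 \eta$ is at most
$1/(n+1)$. Start from AdS, where $\ell_k = 0$ and $t_n = \xi + n\pi$. Apply
Proposition \ref{propback} repeatedly, each time choosing $\eps$ so that
$\eta_n = \eta$. We keep the total change in the boundary time of the $n$-th
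passage below $\pi/2$. After $i$ steps we have $\ell_n \ge c_1 \eta i$, which
eventually exceeds $\ell$.

For $-1 \le k \le n$, let $\eta_{k,i}$ be the value of $\eps^2 \kappa_k^3$ at
step $i$. Put $S_{k,i} = 3c_1 \sum_{i' \le i} \eta_{k,i'}$. Before step $i$ we
have $3\ell_k \ge S_{k,i-1}$. So for $k \ge 0$,
\[
\eta_{k-1,i} = \eta_{k,i} \exp(-3\ell_k) \le \eta_{k,i} \exp(-S_{k,i-1}).
\]
The increments of $S_{k,i}$ are at most $\theta$. Summing over the steps and
comparing with an integral gives
\[
S_{k-1,i} \le \exp(\theta) \big( 1 - \exp(-S_{k,i}) \big) \le
\exp(\theta) \Big( \frac{1}{S_{k,i}} + \frac12 \Big)^{-1}.
\]
Applying this for $k = n, n-1, \ldots, 0$, we obtain
\[
\frac{1}{S_{-1,i}} \ge \frac{n+1}{2} \exp(-(n+1)\theta) \ge \frac{n+1}{6}.
\]
Thus the sum of the numbers $\eps^2$ is at most $2/(c_1(n+1))$, however many
steps are taken. We can take $C_1 = 10 C_0^2/c_1$.
\end{proof}

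\section{Formation of a trapped surface} \label{sec6}

In this section we prove Theorem \ref{thm1}. Fix $\Theta \in C_c^\infty(0,1)$
with $\int \Theta'^2 = 1$. Let $\Lambda$ be a large absolute constant and let
$e_0$ be a small one; both are determined in Subsection \ref{subsec6.2}.
Given $\nu$, let $n \ge 1$ be the least integer with
$C_1/(n+1) \le \nu^2/2$. Take a background from Proposition \ref{propiter},
with $\ell$ large in terms of $n$, $\nu$, $\Lambda$ and $e_0$. Put
\[
\eps = \Lambda \kappa_n^{-3/2}, \qquad w = \delta/\kappa_n.
\]

\subsection{The last wave} \label{subsec6.1}

Fix a time $t_* < t_n$ at which the ray is on its last ingoing leg. Choose $H$
so that $\omega_2 \ge \frac12 \kappa_{n-1}^{-3}$ on $[0,t_*]$ and
$\omega_2 \ge \frac12 \kappa_n^{-3}$ on $[0,T]$. For $t \in [t_*,t_n]$, let
$x(t) \in [0,\pi/2)$ now denote the position of the ray. Define
$t' < T_\delta < t_n$ by $x(t') = \delta^{1/2}$ and
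$x(T_\delta) = \frac12 \delta^{1/2}$.

On $[t_*,T_\delta]$, define a thin shell $Z^s = (z^s, z^s_t/a^0)$ by
\[
r^{3/2} z^s = \eps \delta^{3/2} \,
\Theta \Big( \frac{v - \xi - n\pi}{2\delta} \Big).
\]
Let $Z$ solve (\ref{wave}) with $\beta = 0$ and $Z(t_*) = Z^s(t_*)$. In each
pair of $Z^s(t_*)$, the terms $\phi - \psi'$ and $V^{1/2}\psi$ are of lower
order than $\phi + \psi'$. The powers of $v'$ in the leading term cancel
against those in $h_j$. Since $H(\xi) = 1$, it follows that $Z$ is a wave of
size $\eps$.

The function $\psi = r^{3/2} z^s$ satisfies $(\psi_t/a^0)_t = (a^0 \psi')'$.
So $Z^s$ solves (\ref{lin}) with $\alpha = 0$ and
$\nn{G} = O(\delta/x(t)^2)$. The time integral of this is $O(\delta^{1/2})$.
Lemma \ref{lemlin} gives
\begin{equation} \label{shell}
\sup_{[t_*,T_\delta]} \nn{Z - Z^s}^2 +
\int_{t_*}^{T_\delta} \cD[Z - Z^s] \, dt = o(1).
\end{equation}
From the definition, $\vartheta[Z^s] = O(\delta)$ and
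$\cD[Z^s] = O(\delta/x(t)^2)$. Hence $[t_*,T_\delta]$ contributes $o(1)$ to
the last two quantities in (\ref{hyp}). On $[0,t_*]$ we use (\ref{local}) and
(\ref{wavediss}). We find that (\ref{hyp}) holds with $K = 2\Lambda$ and
\[
\sigma \lesssim \eps \kappa_{n-1}^{3/2} \le \Lambda \exp(-3\ell/2).
\]

For large $\ell$, Proposition \ref{propadd} gives a smooth solution $X$ on
$[0,T_\delta]$. By (\ref{cost}), it satisfies $|X(0)|_2 \le \nu$. The boundary
time corresponding to $t'$ is at most $(n+1)\pi \le C\nu^{-2}$.

Put $I' = (0, 3\delta^{1/2})$. On $I'$ the background satisfies
$\|D_1X^0\|_{I'} = O(\delta^{3/2})$ and $\|D_2X^0\|_{I'} = O(\delta)$.
Combine this with (\ref{local}), (\ref{concl}) and (\ref{shell}). For large
$\ell$ and small $\delta$, we obtain
\begin{equation} \label{near}
w^{-1} \|D_1(X - Z^s)\|_{I'} + \|D_2(X - Z^s)\|_{I'} \le e_0,
\qquad t \in [t',T_\delta].
\end{equation}

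\subsection{Collapse of the shell} \label{subsec6.2}

Let $C_{\rm in}$ and $C_{\rm out}$ be the future ingoing and outgoing null
cones of the sphere $(t,x) = (t', \delta^{1/2})$. At time $t'$, the shell lies
outside this sphere. Multiply $(X - Z^s)(t')$ by a cutoff that is one on
$(0,2\delta^{1/2})$ and vanishes off $I'$. If $e_0$ is small then Proposition
\ref{propCS}, with $T = \pi$, applies to the resulting data. They agree with
the data of $X$ on a neighborhood of the ball $x \le \delta^{1/2}$. By
uniqueness in the domain of dependence, $C_{\rm in}$ extends smoothly to the
center in the development of $X$.

Rescale the metric by $w^{-2}$. From now on $r$ denotes the rescaled area
radius, and $\psi = r^{3/2} B$. We use double null coordinates, in which the
quotient metric is $- \Omega^2 du \, d\ub$. We normalize them so that
$\ub = 0$ and $r = -u$ on $C_{\rm in}$, while $u = -r_0$ and $r = r_0 + \ub$
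on $C_{\rm out}$. Then $r_0 \rightarrow \infty$ and $wr_0 \rightarrow 0$ as
$\delta \rightarrow 0$. The vacuum equations are (cf. \cite{Dold (2018)})
\begin{align}
(r^2 r_\ub)_u & = - \tfrac12 \Omega^2 r \big( 1 - U(B) + 2w^2r^2 \big),
\label{dn1} \\
\psi_{u\ub} & = (r^{3/2})_{u\ub} \, B - \tfrac18 \Omega^2 r^{-1/2} U'(B),
\label{dn2} \\
(\log \Omega)_{u\ub} & = - 3 B_u B_\ub +
3r^{-2} \big( r_u r_\ub + \tfrac14 \Omega^2 (1 - U(B)) \big) +
\tfrac12 w^2 \Omega^2, \label{dn3} \\
(\Omega^{-2} r_u)_u & = - 2r \Omega^{-2} B_u^2, \qquad
(\Omega^{-2} r_\ub)_\ub = - 2r \Omega^{-2} B_\ub^2. \label{dn4}
\end{align}
The constraints (\ref{dn4}) are propagated by the other equations. We also
have
\begin{equation} \label{dn5}
- 4 \Omega^{-2} r_u r_\ub = 1 + w^2 r^2 - \frac{m}{w^2 r^2}.
\end{equation}

We solve these equations on the rectangle $-r_0 \le u \le -\Lambda$,
$0 \le \ub \le 1$. In the rest of the proof, the constants in $O(\cdot)$ are
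absolute. The symbol $o(1)$ denotes a quantity that is as small as we wish
when $\Lambda$ is large and then $\delta$ is small.

We begin with the data. On $C_{\rm in}$, Proposition \ref{propCS},
(\ref{mass}), (\ref{near}) and (\ref{sob}) give
\[
m = O(w^2), \qquad \psi = O(r^{1/2}), \qquad \psi_u = O(1).
\]
Along $C_{\rm out}$, for $0 \le \ub \le 1$, we have $a/a^0 \rightarrow 1$ and
$v' \rightarrow \kappa_n$ as $\delta \rightarrow 0$. So the argument of
$\Theta$ in $z^s$ converges to $\ub$ in $C^1$. By (\ref{near}) and
(\ref{sob}), on $C_{\rm out}$,
\[
\psi_\ub = \Lambda \Theta'(\ub) + O(1).
\]
Equations (\ref{dn4}) and (\ref{dn5}) then give $\Omega^2 = 4 + o(1)$ on both
cones, and $r_\ub = 1 + o(1)$ on $C_{\rm in}$.

Suppose that on a subrectangle containing the corner $(-r_0,0)$,
\begin{equation} \label{dnboot}
2 \le \Omega^2 \le 8, \qquad |r_u + 1| \le \tfrac12, \qquad
|r_\ub| \le 3, \qquad |\psi| \le C_2 (\Lambda + |u|^{1/2}),
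\end{equation}
where $C_2$ is a large absolute constant. Then $|r + u| \le 3$ and
$B = O(\Lambda^{-1/2})$. By (\ref{dn1}), $r_{u\ub} = O(1/r)$, so
$r_u = -1 + o(1)$. By (\ref{dn2}),
$\psi_{u\ub} = O(\Lambda r^{-2} + r^{-3/2})$. Integrating in each variable
gives
\[
\psi_\ub = \Lambda \Theta'(\ub) + O(1), \qquad \psi_u = O(1).
\]
Integrating the first of these from $C_{\rm in}$ improves the bound on $\psi$
in (\ref{dnboot}), once $\Lambda$ is large. It also follows that
\[
B_\ub = r^{-3/2} \big( \Lambda \Theta'(\ub) + O(1) \big), \qquad
B_u = O(r^{-3/2}).
\]
The right-hand side of (\ref{dn3}) is therefore $O(r^{-2})$, and
$\Omega^2 = 4 + o(1)$. Finally, integrating the second equation in
(\ref{dn4}) from $C_{\rm in}$ gives
\begin{equation} \label{trap}
r_\ub = 1 - \frac{2\Lambda^2}{u^2} \int_0^\ub \Theta'^2 + o(1).
\end{equation}

All of the bounds (\ref{dnboot}) have been improved. The system
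(\ref{dn1})--(\ref{dn3}) is semilinear, $r$ is bounded below, and the first
derivatives that occur in it are bounded. Hence the solution is smooth on the
whole rectangle. The rectangle lies in the future Cauchy development of the
ball $\{t'\} \times I'$.

At $(u,\ub) = (-\Lambda,1)$, we have $r_u = -1 + o(1)$ and, by (\ref{trap}),
$r_\ub = -1 + o(1)$. Both future null expansions of this three-sphere are
negative, so it is trapped. This proves Theorem \ref{thm1}. \qed

\section{Discussion} \label{sec7}

We showed that a weak gravitational wave, concentrated at a scale that tends
to zero, leaves a definite backreaction on the blueshift of a null ray.
Repeating this at successively smaller scales gave the instability. The
geometry of AdS entered through the periodicity of its linear waves, which
makes the rescaling limit the same at each passage, up to its amplitude.

The bound $C\nu^{-2}$ on the collapse time agrees with the time scale found
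numerically in \cite{Bizon-Rostworowski (2011),Bizon-Rostworowski (2017)}.
Proposition \ref{propCS} shows that the collapse time tends to infinity as
$\nu \rightarrow 0$, but it does not give a matching lower bound.

Our data are smooth, but we have no control of their norms above the critical
regularity. Whether data that are small in $|\cdot|_j$ for large $j$ can
collapse is not decided here, nor is the behavior of generic small data.
The four-dimensional vacuum problem has no symmetry reduction like
(\ref{metric}). There one would also have to control how each wave spoils the
refocusing of the waves at smaller scales.

\end{document}
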